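\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathcal E}
\newcommand{\Lie}{\mathcal L}
\newcommand{\Hd}{\mathcal H}
\newcommand{\Or}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\ua}{\underline{\alpha}}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Wr}{Wr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Stability of Yang--Mills fields on Schwarzschild black hole backgrounds}
\author{Claude}
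\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Coulomb solutions of the Yang--Mills equations outside a Schwarzschild black hole are nonlinearly asymptotically stable, for any compact gauge group and without symmetry assumptions. The result covers the zero field and all charges $q$ with $|\ad q|\le\sqrt2$. Perturbations decay polynomially, up to the event horizon and null infinity, and leave behind a Coulomb field with a nearby charge. The proof combines a gauge covariant local energy estimate with a spectral analysis of the low angular modes, which are superradiant.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the long time behavior of Yang--Mills fields outside a Schwarzschild black hole. Scalar waves on this background satisfy robust local energy estimates \cite{BSt,DR1,MMTT}, and a main reason for wanting such estimates is their use in nonlinear problems. In \cite{MMTT} they led to Strichartz estimates and to small global solutions of the energy critical wave equation. Here we prove local energy estimates for nonabelian gauge fields, and deduce that the Coulomb fields of the black hole are asymptotically stable.

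Let $G$ be a compact matrix group, with an invariant inner product on its Lie algebra $\g$. A $\g$-valued $1$-form $A$ defines a covariant derivative $D$ with curvature $F=dA+\frac12[A\wedge A]$. The Yang--Mills equations are
\begin{equation}\label{YM}
D^\mu F_{\mu\nu}=0 .
\end{equation}
In Minkowski space their solutions are global \cite{EM,KM}, and the local energy of localized solutions of any size decays \cite{GS}. On the Schwarzschild space-time smooth solutions are still global \cite{CS}, but they need not decay. The black hole can hold a charge, and for $G=SU(2)$ there are also nonabelian static solutions \cite{BRZ,HH}.

We normalize the mass to be $1$ and set
\[
N=1-\frac2r,\qquad V=\frac N{r^2},\qquad x=r+2\log(r-2)-3,\qquad u=\frac{t-x}2,\qquad v=\frac{t+x}2 .
\]
The metric in the exterior region is then
\begin{equation}\label{metric}
ds^2=r^2(-4V\,du\,dv+d\omega^2).
\end{equation}
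The photon sphere is $\{x=0\}$. For $x\le0$ we have $N\approx V\approx e^{x/2}$, and for $x\ge0$ we have $r\approx1+x$. We work in
\[
\M=\{u\ge0,\ v\ge0\},
\]
which we foliate by the level sets $\Sigma_\tau$ of $\tau=\min(u,v)$. Each leaf consists of an ingoing null cone which reaches the event horizon and an outgoing one which reaches null infinity. We write $\la\tau\ra=1+\tau$.

The curvature splits as
\[
F=2V\rho\,du\wedge dv+dv\wedge\alpha+du\wedge\ua+\sigma\,\mathrm{vol}_{\mathbb S^2},
\]
where $\rho,\sigma$ are functions and $\alpha,\ua$ are $1$-forms on the spheres. We measure tensors on the spheres with the unit round metric, and denote by $\nabla$ their angular covariant derivative, which includes the connection $A$. The gauge invariant norms
\[
\|\xi\|_k^2=\sum_{j\le k}\int_{\mathbb S^2}|\nabla^j\xi|^2,\qquad \|\xi\|=\|\xi\|_0,\qquad \|\xi\|_\infty=\sup_{\mathbb S^2}|\xi|
\]
are functions of $(u,v)$. We also set
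\[
\Phi=(\rho,\sigma),\qquad \psi=\nabla\Phi .
\]

For each $q\in\g$ the Coulomb field $A^q=q\,r^{-1}dt$ is a stationary solution of \eqref{YM}. It has $\rho=q$, while $\alpha$, $\ua$, $\sigma$ and $\psi$ vanish. Up to gauge it depends only on the adjoint orbit $\Or_q$ of $q$. The strength of its coupling to perturbations is the operator norm $|\ad q|$. Our main result is as follows.

\begin{theorem}\label{main}
Let $q\in\g$ with $|\ad q|\le\sqrt2$, and let $1<\beta\le\frac32$ and $\frac12<\gamma<\beta-\frac12$. There is $\e_0>0$ with the following property. Let $A$ be a smooth solution of \eqref{YM} in $\M$, with angular part $A_{\mathbb S}$. Assume that for some $\e\le\e_0$, and in some gauge,
\begin{equation}\label{data}
\begin{gathered}
\|A_{\mathbb S}\|_{H^{11}(\mathbb S^2)}+\|\rho-q\|_{H^{10}(\mathbb S^2)}\le\e\quad\text{at }u=v=0,\\
\|\alpha\|_{11}\le\e r^{-\beta}\quad\text{on }u=0,\qquad \|\ua\|_{11}\le\e N\quad\text{on }v=0 .
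\end{gathered}
\end{equation}

a) For all $\tau_0\ge0$ the energy and the local energy satisfy
\begin{multline}\label{mainenergy}
\int_{u=\tau_0,\,x\ge0}\bigl(\|\alpha\|_8^2+V\|\psi\|_7^2\bigr)dv+\int_{v=\tau_0,\,x\le0}\Bigl(\frac1N\|\ua\|_8^2+V\|\psi\|_7^2\Bigr)du\\
+\iint_{\tau\ge\tau_0}\Bigl(\frac Nr\|\alpha\|_7^2+\frac1{Nr^2}\|\ua\|_7^2+\frac N{r^3}\|\psi\|_6^2\Bigr)du\,dv\lesssim\e^2\la\tau_0\ra^{-2\gamma}.
\end{multline}

b) There is $q_\infty\in\g$ with $|q_\infty-q|\lesssim\e$ such that throughout $\M$
\begin{equation}\label{mainpoint}
\begin{gathered}
|\alpha|\lesssim\e\la v\ra^{-\gamma}r^{-\frac12},\qquad |\ua|\lesssim\e N\la\tau\ra^{-\gamma},\\
|\sigma|+|\psi|+\dist(\rho,\Or_{q_\infty})\lesssim\e\la\tau\ra^{-\gamma}\min(r,\la\tau\ra)^{\frac12}.
\end{gathered}
\end{equation}
\end{theorem}

The quantities in \eqref{data} are the free characteristic data, and only their angular derivatives are required to be small. The exponent $\beta=1$ is the scale invariant one, while data which are smooth at null infinity satisfy $\alpha=O(r^{-2})$. The vector field $N^{-1}\partial_u$ is regular at the event horizon, so the estimates do not degenerate there.

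The theorem also applies to the Cauchy problem. Write $A^q$ in the gauge $q(r^{-1}-\frac12)dt$, in which it is smooth on the Kruskal extension. Take data on a slice $t=const$ which agree with those of $A^q$ outside a fixed compact set and are close to them in $C^\infty$. The solution is global by \cite{CS}. Translate $t$ so that the cone $u=0$ meets the slice beyond the compact set. Then $\alpha=0$ on the part of the cone above the slice. The rest of $\Sigma_0$ has compact closure, so \eqref{data} follows from Cauchy stability.

For the Maxwell equations, convergence to a Coulomb field on the Schwarzschild space-time is well understood \cite{Bl,ST,ABB,MTT,Pa}. Ghanem \cite{Gh} identified the Morawetz estimate near the photon sphere as the obstacle to a nonabelian theory. The closest result to ours is due to Ghanem and H\"afner \cite{GH}. It gives decay of small, purely magnetic, spherically symmetric $SU(2)$ fields, for which the system becomes one scalar equation in $1+1$ dimensions and there is no charge. To our knowledge Theorem~\ref{main} is the first decay result for Yang--Mills fields on a black hole without symmetry, even when $q=0$. For abelian fields coupled to a charged scalar we refer to \cite{LS,Ya} in Minkowski space, to \cite{VdM} for small charges on black holes in spherical symmetry, and to the recent preprint \cite{GMA}.

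The proof has to deal with three issues. The first is the charge. In the abelian case it is a constant which can be subtracted. Here it changes in time and acts on the rest of the field. We use $\psi=\nabla\Phi$ as the main unknown. For the Maxwell equations this quantity appears in \cite{ABB,Pa}. In the nonabelian case a cancellation shows that $\psi$ solves a covariant Regge--Wheeler equation whose right hand side is quadratic in decaying quantities. The charge enters only through the covariant derivatives.

The second issue is trapping. The local energy norm degenerates at the photon sphere, as in \cite{MMTT}. However, $\alpha$ and $\ua$ are recovered from the null derivatives of $\psi$ by an elliptic system on the spheres. As a result the nonlinear terms have one derivative to spare, which compensates for the degeneracy. At the horizon and at infinity we use the red shift multiplier and the $r^p$ hierarchy of Dafermos and Rodnianski \cite{DR1,DR2}.

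The third issue is superradiance. When $q$ is not small, perturbations can extract energy from the Coulomb field, and we need a mode stability result. In other superradiant problems such results were proved in \cite{Wh,SR,Hi}. We obtain ours from the WKB energy functional which \cite{MMTT} uses near the photon sphere. It shows that the amplitude of a real mode is monotone, a property of the kind studied by Hartman \cite{Ha}.

We do not treat rotating black holes, data which are small only in energy, or charges with $|\ad q|>\sqrt2$. The last restriction makes the zero frequency potential nonnegative to leading order at infinity. For comparison, the field of a point charge in Minkowski space is linearly unstable when $|\ad q|>\frac32$ \cite{Ma}.

\section{The curvature equations}

Since \eqref{YM} is conformally invariant, we may drop the factor $r^2$ in \eqref{metric}. Use an oriented orthonormal frame on the sphere, with $(*\xi)_1=\xi_2$, $(*\xi)_2=-\xi_1$ and $\curl\xi=\dv{*\xi}$. Then \eqref{YM} and the Bianchi identity read
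\begin{equation}\label{null}
\begin{aligned}
D_v\rho&=-\dv\alpha,& D_v\sigma&=\curl\alpha,& D_u\alpha&=-V(\nabla\rho+*\nabla\sigma),\\
D_u\rho&=\dv\ua,& D_u\sigma&=\curl\ua,& D_v\ua&=V(\nabla\rho-*\nabla\sigma).
\end{aligned}
\end{equation}
We have $D_v=D_t+D_x$, $D_u=D_t-D_x$ and
\[
[D_v,\nabla]=\ad\alpha,\qquad [D_u,\nabla]=\ad\ua,\qquad [D_u,D_v]=2V\ad\rho .
\]
Let $\Delta=\nabla_a\nabla_a$ and
\[
P=\tfrac12(D_uD_v+D_vD_u)-V\Delta=D_t^2-D_x^2-V\Delta .
\]
From \eqref{null} we obtain
\begin{equation}\label{FI}
P\rho=[\alpha_a,\ua_a],\qquad P\sigma=[\alpha_a,*\ua_a].
\end{equation}
For a $\g$-valued function $\phi$,
\begin{align*}
(D_t^2-D_x^2)\nabla\phi&=\nabla(D_t^2-D_x^2)\phi+[\alpha,D_u\phi]+[\ua,D_v\phi]+\tfrac12[D_u\alpha+D_v\ua,\phi],\\
\Delta\nabla\phi&=\nabla\Delta\phi+\nabla\phi-2[\sigma,*\nabla\phi]-[*\nabla\sigma,\phi].
\end{align*}
Since $D_u\alpha+D_v\ua=-2V{*\nabla\sigma}$, the terms containing the undifferentiated $\phi$ cancel in $P$. Thus
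\begin{equation}\label{comm}
(P+V)\nabla\phi=\nabla P\phi+[\alpha,D_u\phi]+[\ua,D_v\phi]+2V[\sigma,*\nabla\phi].
\end{equation}
We write $\xi\cdot\zeta$ for any bilinear expression whose coefficients are smooth functions on $\mathbb S^2$ independent of $A$. Taking $\phi=\rho,\sigma$ in \eqref{comm} gives our main equation,
\begin{equation}\label{RW}
(P+V)\psi=\alpha\cdot\nabla\ua+\nabla\alpha\cdot\ua+V\sigma\cdot\psi .
\end{equation}

We need some estimates on the spheres. Kato's inequality gives $\|\xi\|_\infty\lesssim\|\xi\|_2$, uniformly in the connection. Commuting $D_v$ with $\nabla^j$ produces terms $\nabla^i\alpha\cdot\nabla^l\xi$ with $i+l<j$, so
\begin{equation}\label{transport}
\bigl|\partial_v\|\xi\|_j\bigr|\lesssim\|D_v\xi\|_j+\|\alpha\|_{\max(8,j-1)}\|\xi\|_j,\qquad 3\le j\le10 .
\end{equation}
The same holds with $u,\ua$ in place of $v,\alpha$.

\begin{lemma}\label{sphere}
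If $\|\sigma\|_\infty$ is small enough then $\|\sigma\|_\infty\lesssim\|\nabla\sigma\|_\infty$, and each $\g$-valued $1$-form $\xi$ satisfies
\begin{equation}\label{hodge}
\|\xi\|_1^2\lesssim\|\dv\xi\|^2+\|\curl\xi\|^2,\qquad \|\xi\|_1^2\ge1.99\,\|\xi\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Use the gauge which is parallel along the meridians from the north pole. In polar coordinates $A_\theta=0$ and $\partial_\theta A_\varphi=\sigma\sin\theta$. The holonomy around a circle of latitude is $1-\int A_\varphi d\varphi+O(\|\sigma\|_\infty^2)$, and it tends to $1$ as $\theta\to\pi$. Hence the mean of $\sigma$ in this gauge is $O(\|\sigma\|_\infty^2)$. Its oscillation is $O(\|\nabla\sigma\|_\infty)$, and the first bound follows.

Integration by parts gives
\[
\|\xi\|_1^2=\|\dv\xi\|^2+\|\curl\xi\|^2+O(\|\sigma\|_\infty\|\xi\|^2).
\]
Since $|\dv\xi|^2+|\curl\xi|^2\le2|\nabla\xi|^2$, this implies both bounds in \eqref{hodge}.
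\end{proof}

Let $\Lie^I$ denote a product of $|I|$ covariant Lie derivatives along the three rotation fields. Then $\sum_{|I|\le k}\|\Lie^I\xi\|_l\approx\|\xi\|_{k+l}$. We set
\[
\psi_I=\Lie^I\psi,\qquad S_I=(P+V)\psi_I .
\]

\begin{lemma}\label{elliptic}
Assume that $|\rho|\le|q|+1$ and that $\|\sigma\|+\|\psi\|_7\le c$, with $c$ small enough.

a) For $k\le8$ and $|J|+l\le8$ we have
\[
\sum_{|I|\le k}\|D_v\psi_I\|\approx\|\alpha\|_{k+2},\qquad \|D_v\psi_J\|_l\lesssim\|\alpha\|_{|J|+l+2},
\]
and the same holds for $D_u$ and $\ua$.

b) For $6\le k\le8$ and $|I|\le k$ we have
\begin{equation}\label{source}
\|S_I\|\lesssim\|\alpha\|_6\|\ua\|_{k+1}+\|\alpha\|_{k+1}\|\ua\|_6+V\|\psi\|_6\|\psi\|_k .
\end{equation}
\end{lemma}

\begin{proof}
a) Set $\Hd\alpha=(-\dv\alpha,\curl\alpha)$. Then $D_v\psi=\nabla\Hd\alpha+[\alpha,\Phi]$, and so
\begin{equation}\label{Dvpsi}
D_v\psi_I=\Lie^I\nabla\Hd\alpha+\sum_{i+j\le|I|}\nabla^i\alpha\cdot\nabla^j\Phi .
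\end{equation}
The upper bounds follow by placing $\nabla^i\alpha$ in $L^\infty$.

For the lower bound, note that $\ad\rho$ is skew. Therefore, with the $L^2(\mathbb S^2)$ inner product,
\[
\la D_v\nabla\rho,\alpha\ra=\|\dv\alpha\|^2,\qquad \la D_v\nabla\sigma,*\alpha\ra=-\|\curl\alpha\|^2+O(c\|\alpha\|^2).
\]
By \eqref{hodge} we get $\|\alpha\|_1\lesssim\|D_v\psi\|$. Next apply \eqref{hodge} to $\Lie^I\alpha$ with $|I|\le k+1$. The commutator of $\Hd$ and $\Lie^I$ consists of terms $\nabla^i\sigma\cdot\nabla^j\alpha$ with $i+j\le k$, which are $O(c\|\alpha\|_{k+2})$. Hence $\|\alpha\|_{k+2}\lesssim\|\Hd\alpha\|_{k+1}$. In \eqref{Dvpsi} the terms with $j\ge1$ are $O(c\|\alpha\|_{k+2})$, and those with $j=0$ are $O(\|\alpha\|_k)$. Thus
\[
\|\alpha\|_{k+2}\lesssim\sum_{|I|\le k}\|D_v\psi_I\|+\|\alpha\|_{\max(k,1)},
\]
and we conclude by induction on $k$. The proof for $\ua$ is identical.

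b) Rotations are isometries of the sphere, so the commutator of $P$ with one of the Lie derivatives comes only from $F$. By \eqref{null} it has the form
\[
[P,\Lie]\xi=\alpha\cdot D_u\xi+\ua\cdot D_v\xi+V(\sigma\cdot\nabla\xi+\sigma\cdot\xi+\psi\cdot\xi).
\]
Together with \eqref{RW}, this expresses $S_I$ as a sum of two kinds of terms.

The first kind is $\nabla^i\alpha\cdot\nabla^j\ua$ with $i+j\le k+1\le9$, where a factor $\nabla^j\ua$ may be replaced by $\nabla^lD_u\psi_J$ with $l+|J|+2=j$, and similarly for $\alpha$. By part (a) such a replacement does not affect the estimates. One of $i,j$ is at most $4$, and we place that factor in $L^\infty$.

The second kind is $V\sigma\cdot\nabla^j\psi$ with $j\le k$, or $V\nabla^i\psi\cdot\nabla^j\psi$ with $i+j<k$. These are bounded in the same way, using $\|\sigma\|_\infty\lesssim\|\psi\|_2$ from Lemma~\ref{sphere}.
\end{proof}

\section{The Morawetz-type estimate}

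Fix $\delta>0$ so small that
\[
p:=2\gamma+\delta<2\beta-1 .
\]
Then $1+\delta<p<2$. From now on $s\in[\delta,p]$. In order to work with finite quantities we also fix $T\ge0$ and $U\ge T+3$, and for $0\le\tau_0\le T$ we set
\[
\M(\tau_0)=\{\tau_0\le\tau\le T,\ u\le U,\ v\le U\}.
\]
Integrals and suprema are taken within this region, with the measure $du\,dv$. No constant depends on $s,\tau_0,T$ or $U$.

For a $\g$-valued $1$-form $w$ on the spheres write
\[
e_+=\|D_vw\|^2,\qquad e_-=\|D_uw\|^2,\qquad e_1=\|w\|_1^2,\qquad e_0=\|w\|^2 .
\]
Let $f=1-3/r$, so that $|f|\approx\min(|x|,1)$. We define the energy and the local energy norm by
\begin{align*}
E_s[w](\tau_0)&=\int_{u=\tau_0}(r^se_++Ve_1)\,dv+\int_{v=\tau_0}(N^{-1}e_-+Ve_1)\,du,\\
\|w\|_{LE_s}^2&=\sup_u\int(r^se_++Ve_1)\,dv+\sup_v\int(N^{-1}e_-+Ve_1)\,du+\iint\mathfrak d,
\end{align*}
where
\[
\mathfrak d=f^2\bigl(Nr^{s-1}e_++N^{-1}r^{-1-\delta}e_-+Nr^{s-3}e_1\bigr)+1_{|x|\le2}\bigl(\|D_xw\|^2+e_0\bigr).
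\]
For the inhomogeneous term let $\varpi=N^{-\frac12}r^{\frac{s+1}2}$ if $|x|>1$ and $\varpi=\la\tau\ra^\gamma$ if $|x|\le1$. We set
\[
\|S\|_{LE_s^*}=\inf\Bigl(\|\varpi S_1\|_{L^2}+\|r^{\frac s2}S_2\|_{L^1_uL^2_v}+\|r^{\frac{1+\delta}2}S_2\|_{L^2}\Bigr).
\]
The infimum is over all functions $S_1,S_2\ge0$ of $(u,v)$ with $\|S\|\le S_1+S_2$ and $S_2$ supported in $x\ge1$.

Two consequences of these definitions will be used near the photon sphere:
\begin{equation}\label{trace}
\iint_{|x|\le1}\la\tau\ra^{-2\gamma}(e_++e_-+e_1)+\sup_{|x|\le1}\int e_0\,dt\lesssim\|w\|_{LE_s}^2 .
\end{equation}
The first bound follows from the fluxes, since $2\gamma>1$. For the second, when $2\tau_0+1\le t\le2T$ we use the Sobolev inequality in $x\in[-1,1]$. The remaining times have measure at most $2$, and there we use $e_0\lesssim\|w\|_{LE_s}^2$, which is the Sobolev inequality along $\Sigma_\tau$.

\begin{proposition}\label{morawetz}
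Assume that $|\rho|\le|q|+1$ and that, for a small enough $c$,
\begin{equation}\label{small}
|\sigma|\le c,\quad |\alpha|\le c\la v\ra^{-\gamma}r^{-\frac12},\quad |\ua|\le cN\la\tau\ra^{-\gamma},\quad \int\sup_{x\ge1}\|\ua\|_\infty\,du\le c .
\end{equation}
If $(P+V)w=S$ in $\M(\tau_0)$ then
\begin{gather}
\|w\|_{LE_s}^2\lesssim E_s[w](\tau_0)+\|S\|_{LE_s^*}^2+\iint f^2Nr^{s-3}e_0,\label{LE}\\
\iint_{|x|\le1}(e_++e_-)\lesssim\|w\|_{LE_s}^2+\|S\|_{LE_s^*}^2+\iint_{|x|\le2}e_1 .\label{LE2}
\end{gather}
\end{proposition}

The last term in \eqref{LE} is caused by the charge. To prove the proposition we write the equation in the two forms
\begin{equation}\label{twoforms}
D_uD_vw+V(1-\Delta)w=S+V[\rho,w],\qquad D_vD_uw+V(1-\Delta)w=S-V[\rho,w].
\end{equation}
Let $h_+,h_-,h$ be functions of $x$, and let a prime denote $\partial_x$. Pair the first equation with $2h_+D_vw+hw$ and the second with $2h_-D_uw$, and integrate over the sphere. This gives
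\begin{equation}\label{div}
\partial_uJ^u+\partial_vJ^v+\mathcal Q=Z_1+Z_2+Z_3,
\end{equation}
where
\begin{gather*}
J^u=h_+e_++h_-Ve_1+\tfrac12h\,\partial_ve_0,\qquad J^v=h_-e_-+h_+Ve_1+\tfrac12h'e_0,\\
\mathcal Q=h_+'e_+-h_-'e_--\bigl((h_+-h_-)V\bigr)'e_1+h\bigl(Ve_1-\la D_uw,D_vw\ra\bigr)-\tfrac12h''e_0,
\end{gather*}
and
\begin{gather*}
Z_1=\la S,2h_+D_vw+2h_-D_uw+hw\ra,\qquad Z_2=2V\la[\rho,w],h_+D_vw-h_-D_uw\ra,\\
Z_3=2V\la[h_+\alpha_a+h_-\ua_a,w],\nabla_aw\ra .
\end{gather*}

\begin{lemma}\label{multiplier}
There are smooth functions $h_+,h_-,h$ such that

(i) $h_+\approx r^s$, $h_-\approx N^{-1}$, $h_+(0)=h_-(0)$ and $|h|+|h'|\lesssim V$;

(ii) $J^u\gtrsim r^se_++Ve_1$ and $J^v\gtrsim N^{-1}e_-+Ve_1$;

(iii) $\mathcal Q\gtrsim\mathfrak d$ whenever $e_1\ge1.99\,e_0$.
\end{lemma}

We first derive the proposition from this lemma.

\begin{proof}[Proof of Proposition~\ref{morawetz}]
Integrate \eqref{div} over $\M(\tau_0)\cap\{u\le u_1,\ v\le v_1\}$. The future boundary consists of null segments, on which we use (ii). By (i) the past boundary contributes $O(E_s[w](\tau_0))$. By \eqref{hodge} we may use (iii). Taking the supremum over $u_1,v_1$ we obtain
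\[
\|w\|_{LE_s}^2\lesssim E_s[w](\tau_0)+\iint|Z_1|+|Z_2|+|Z_3| .
\]

We have $|Z_1|\lesssim m\|S\|$ with $m=r^se_+^{1/2}+N^{-1}e_-^{1/2}+Ve_0^{1/2}$. If $|x|>1$ then $m\lesssim\varpi\mathfrak d^{1/2}$, and if $|x|\le1$ we can use \eqref{trace}. In $x\ge1$ the first term of $m$ is $r^{s/2}$ times a function in $L^\infty_uL^2_v$, and the others are $O(r^{(1+\delta)/2}\mathfrak d^{1/2})$. Hence
\[
\iint m\|S\|\lesssim\|w\|_{LE_s}\|S\|_{LE_s^*}.
\]

For $Z_2$ we use $h_+(0)=h_-(0)$ to write
\[
\|h_+D_vw-h_-D_uw\|\lesssim\|D_xw\|+|f|\bigl(r^se_+^{1/2}+N^{-1}e_-^{1/2}\bigr).
\]
This gives $|Z_2|\lesssim\mathfrak d^{1/2}(Nr^{s-3}e_0)^{1/2}$. By \eqref{trace}, the integral of $e_0$ over $|x|\le\eta$ is $O(\eta\|w\|_{LE_s}^2)$. Therefore, for each $\theta>0$,
\[
\iint|Z_2|\le\theta\|w\|_{LE_s}^2+C_\theta\iint f^2Nr^{s-3}e_0 .
\]

Finally $|Z_3|\lesssim V(r^s\|\alpha\|_\infty+N^{-1}\|\ua\|_\infty)(e_0e_1)^{1/2}$. By \eqref{small} this is $O(c\mathfrak d)$ in $x\le-1$. In $|x|\le1$ it is $O(c\,\mathfrak d^{1/2}\la\tau\ra^{-\gamma}e_1^{1/2})$, and \eqref{trace} applies. In $x\ge1$ we have $r|\alpha|\lesssim c$, because $r\lesssim\la v\ra$, so the $\alpha$ term is $O(c\mathfrak d)$. For the $\ua$ term we use the last bound in \eqref{small} and the flux of $Ve_1$ through the cones $u=const$. In all, $\iint|Z_3|\lesssim c\|w\|_{LE_s}^2$, and \eqref{LE} follows.

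To prove \eqref{LE2} use \eqref{div} with $h_\pm=0$ and $h=-\chi$, where $\chi\ge0$ is supported in $[-2,2]$ and equals $1$ on $[-1,1]$. Since $\la D_uw,D_vw\ra=\|D_tw\|^2-\|D_xw\|^2$, this bounds $\iint\chi\|D_tw\|^2$ by the right hand side of \eqref{LE2}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{multiplier}]
We begin with $h_\pm=\pm f/4$ and $h=f'/2$. Multipliers of this type are standard for Regge--Wheeler equations \cite{DHR,Pa}. They give
\[
\mathcal Q=f'\|D_xw\|^2-\tfrac12fV'e_1-\tfrac14f'''e_0 .
\]
With $y=1/r\in(0,\frac12)$ we have $V=y^2(1-2y)$ and $\partial_x=-V\partial_y$. Thus
\[
f'=3V,\qquad V'=-2Vyf,\qquad V''=Vy^2(6-40y+60y^2),
\]
and
\[
\mathcal Q=3V\|D_xw\|^2+Vy\Bigl(f^2e_1-\tfrac34y(6-40y+60y^2)e_0\Bigr).
\]
The polynomial $5-34y+60y^2$ has no real roots, so
\[
2f^2-\tfrac34y(6-40y+60y^2)=\tfrac18+\tfrac38(1-2y)(5-34y+60y^2)\ge\tfrac18 .
\]
If $e_1\ge1.99\,e_0$ then $\frac{99}{100}e_1\ge(2-\frac1{16})e_0$. Since $f^2\le1$, we get
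\[
\mathcal Q\ge3V\|D_xw\|^2+Vy\bigl(\tfrac1{100}f^2e_1+\tfrac1{16}e_0\bigr).
\]
Next subtract from $h$ a small multiple of $Vyf^2$. This adds a small multiple of $Vyf^2\|D_tw\|^2$ to $\mathcal Q$. The other new terms are absorbed, because $|(Vyf^2)''|\lesssim Vy$. We arrive at
\begin{equation}\label{bulk}
\mathcal Q\gtrsim\frac Vr\bigl(f^2(e_++e_-+e_1)+\|D_xw\|^2+e_0\bigr).
\end{equation}

Now let $\chi_\pm\ge0$ be smooth, with $\chi_\pm=0$ for $\pm x\le1$ and $\chi_\pm=1$ for $\pm x\ge2$. Consider
\[
h_+=\chi_+r^s,\qquad h_-=\chi_-V^{-1}+\chi_+r^{-\delta},\qquad h=0 .
\]
For $x\le-2$ this gives $\mathcal Q=V'V^{-2}e_-\approx N^{-1}e_-$, which is the red shift effect. For large $x$, since $\delta\le s\le p<2$, it gives
\[
\mathcal Q\gtrsim r^{s-1}e_++r^{-1-\delta}e_-+r^{s-3}e_1 .
\]
For $|x|\le1$ it gives zero, and in the remaining compact set $\mathcal Q=O(e_++e_-+e_1)$. Adding a large multiple of the multiplier in \eqref{bulk} therefore yields (iii).

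Finally add the same large constant to $h_+$ and $h_-$. This does not change $\mathcal Q$, and it ensures (i) and (ii).
\end{proof}

\section{The low angular modes}

The last term in \eqref{LE} can be absorbed at high angular frequencies. For the low ones we study the Coulomb background directly. On $1$-forms the operator $1-\Delta$ of the round sphere has the eigenvalues $L=\ell(\ell+1)$ with $\ell\ge1$. The eigenvalues of $\ad q$ have the form $i\kappa$ with $|\kappa|\le\sqrt2$. Hence for $A=A^q$ the operator $P+V$ is a direct sum of the operators
\[
P_{\kappa,L}=(\partial_t+i\kappa/r)^2-\partial_x^2+LV .
\]
For a scalar function $z(u,v)$ we define $E_s[z]$ as before, with $D=\partial+i\kappa r^{-1}dt$ and $e_1=|z|^2$.

\begin{proposition}\label{low}
Let $\kappa,L$ be as above. Let $z$ be continuous in $\M(\tau_0)$ and smooth on each side of $x=0$, and let
\[
P_{\kappa,L}z=S+\tilde S+\tilde S_0(t)\,\boldsymbol\delta(x),
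\]
where $S$ is continuous and $\boldsymbol\delta$ is the Dirac mass. Then, with a constant depending on $L$,
\begin{equation}\label{lowest}
\|N^{\frac12}r^{\frac{s-3}2}z\|_{L^2}\lesssim E_s[z](\tau_0)^{\frac12}+\|S\|_{LE_s^*}+\|N^{-\frac12}r^{\frac{s+1}2}\tilde S\|_{L^2}+\|\tilde S_0\|_{L^2}.
\end{equation}
\end{proposition}

Taking a Laplace transform in time leads to the equation
\begin{equation}\label{ode}
z''+Qz=0,\qquad Q=(\omega-\kappa/r)^2-LV,\qquad \Im\omega\ge0 .
\end{equation}
Let $z_-$ be the solution asymptotic to $e^{-i(\omega-\kappa/2)x}$ as $x\to-\infty$. For $\omega\ne0$ let $z_+$ be a nonzero solution asymptotic to a multiple of $e^{i\omega x}x^{-i\kappa}$ as $x\to\infty$. Its normalization is fixed below. The Green function is
\[
\mathcal G(x,x';\omega)=\frac{z_-(\min(x,x'))\,z_+(\max(x,x'))}{\Wr(z_+,z_-)},\qquad \Wr(z_1,z_2)=z_1z_2'-z_1'z_2 .
\]
We exclude real modes in Section~\ref{realsec}, estimate $\mathcal G$ in Section~\ref{greensec}, and prove the proposition in Section~\ref{lowsec}.

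\subsection{The analysis at real frequencies}\label{realsec}
The next result holds for charges of any size.

\begin{lemma}\label{real}
If $\kappa\in\R$, $L>0$ and $\omega\in\R\setminus\{0\}$, then $z_-$ and $z_+$ are linearly independent.
\end{lemma}

\begin{proof}
Suppose that $z=z_-$ is a multiple of $z_+$. The flux $j=\Im(\bar zz')$ is constant. It equals $\kappa/2-\omega$ at $-\infty$ and a positive multiple of $\omega$ at $+\infty$. Thus we are in the superradiant range $0<\omega/\kappa<\frac12$.

In the variable $y=1/r$,
\[
Q=(\omega-\kappa y)^2-Ly^2(1-2y)
\]
is a cubic with positive leading coefficient. It is positive at $y=0$ and $y=\frac12$ and negative at $y=\omega/\kappa$. Hence its roots satisfy $y_3<0<y_1<y_2<\frac12$.

We claim that $H=Q^{-1/2}$ is a strictly convex function of $x$ on the two half-lines where $Q>0$. Set $m_k=\sum_i(y-y_i)^{-k}$ and $b=(\frac12-y)^{-1}$. Then $V_y/V=2/y-b$, and
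\[
H''=\tfrac14V^2H\Bigl(m_1^2+2m_2-2m_1\Bigl(\frac2y-b\Bigr)\Bigr).
\]
If $y_2<y<\frac12$ then $m_1>0$ and $m_2>2y^{-2}$, so the bracket exceeds $(m_1-2/y)^2$. If $0<y<y_1$ then $m_1=Q_y/Q<0$, because $Q_y$ is convex and is negative at $0$ and at $y_1$. Also $m_2>b^2$ there, so the bracket exceeds $(|m_1|-b)^2$. This proves the claim.

On the left half-line we use the WKB energy from \cite[Section 3]{MMTT},
\[
\mathcal W=H|z'|^2+H^{-1}|z|^2-H'\phi,\qquad \phi=\Re(\bar zz').
\]
It satisfies $\mathcal W'=-H''\phi$. As $x\to-\infty$ we have $\mathcal W\to2|j|$, $\phi\to0$ and $H'\to0$. Moreover $\mathcal W+H'\phi\ge2|z||z'|\ge2|j|$. Consequently, at each point $x_0$ of the half-line,
\begin{equation}\label{amplitude}
\int_{-\infty}^{x_0}H''(x)\bigl(\phi(x_0)-\phi(x)\bigr)\,dx\ge0 .
\end{equation}
Suppose that $\phi(x_1)\le0$ for some $x_1$. Then $\phi$ attains its minimum over $(-\infty,x_1]$ at some $x_0$, and \eqref{amplitude} forces $\phi=0$ on $(-\infty,x_0]$. Then $|z|$ and $|z'|=|j|/|z|$ are constant there. Since $\phi'=|z'|^2-Q|z|^2$, so is $Q$, which is false. Hence $\phi>0$ on the left half-line.

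Reversing $x$, the same argument shows that $\phi<0$ on the right half-line. But between the two we have $Q\le0$, so $\phi'>0$. This is a contradiction.
\end{proof}

\subsection{The Green function}\label{greensec}

\begin{lemma}\label{green}
Let $L\ge2$ and $|\kappa|\le\sqrt2$. Then $\mathcal G$ is holomorphic in $\Im\omega>0$, and there it satisfies
\begin{equation}\label{greenbound}
|\mathcal G(x,x';\omega)|\lesssim\min\bigl(r(x),r(x')\bigr)\bigl(1+\max(0,-x)\bigr),
\end{equation}
with a constant depending only on $L$.
\end{lemma}

\begin{proof}
{\bf Step 1: large frequencies.} Let $k=\omega-\kappa/r$ with $|\omega|$ large. The functions $k^{-1/2}\exp(\pm i\int k\,dx)$ solve \eqref{ode} up to a potential of size $O(V)$, which is integrable. Since $\Im k\ge0$, Volterra iteration produces multiples of $z_\pm$ which agree with them up to a relative error $O(|\omega|^{-1})$. Hence the Wronskian does not vanish and $|\mathcal G|\lesssim|\omega|^{-1}$. In the rest of the proof $|\omega|$ is bounded.

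{\bf Step 2: solutions near the two ends.} For $x>0$ we compare $Q$ with $Q_0=(\omega-\kappa/x)^2-Lx^{-2}$. Set
\[
\nu=\bigl(L+\tfrac14-\kappa^2\bigr)^{\frac12}\ge\tfrac12 .
\]
This is the only place where the bound on $\kappa$ is needed. The equation with potential $Q_0$ is solved by the Whittaker functions
\[
\zeta_0=M_{-i\kappa,\nu}(-2i\omega x),\qquad \zeta_+=W_{-i\kappa,\nu}(-2i\omega x).
\]
We use their standard properties \cite[\S13.14, \S13.19]{DLMF}. Their Wronskian has modulus $2|\omega|\,\Gamma(1+2\nu)/|\Gamma(\frac12+\nu+i\kappa)|\approx|\omega|$. They satisfy $|\zeta_0|\lesssim b_0$ and $|\zeta_+|\lesssim b_+$, where
\[
b_0=\min(|\omega|x,1)^{\frac12+\nu}e^{x\Im\omega},\qquad b_+=\min(|\omega|x,1)^{\frac12-\nu}e^{-x\Im\omega}.
\]
Each $x$ derivative costs a factor $|\omega|+x^{-1}$, and $|\zeta_+|\approx b_+$ when $|\omega|x$ is small.

The function $b_0$ is increasing, $b_+$ is nonincreasing, and $b_0b_+=\min(|\omega|x,1)$. For large $x$ we have $|Q-Q_0|\lesssim(|\omega|x^{-2}+x^{-3})\log x$. Therefore
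\[
\int_R^\infty|Q-Q_0|\,|\omega|^{-1}b_0b_+\,dx\lesssim R^{-\frac12}.
\]
Fix $R$ large. Volterra iteration from $\infty$, respectively from $R$, gives solutions of \eqref{ode} on $x\ge R$ with
\[
z_+=\zeta_++O(R^{-\frac12}b_+),\qquad z_0=\zeta_0+O(R^{-\frac12}b_0),
\]
together with the corresponding derivative bounds. Evaluating at $R$ shows that $|\Wr(z_0,z_+)|\approx|\omega|$. The functions
\[
\tilde z_+=|\omega|^{\nu-\frac12}z_+,\qquad \tilde z_0=|\omega|^{-\nu-\frac12}z_0
\]
have bounded Cauchy data at $R$, and their Wronskian has modulus $\approx1$. Since $\nu\ge\frac12$, we also have $|\tilde z_+|\lesssim e^{-x\Im\omega}$ for $x\ge R$.

For $x\le R$ we have $Q=(\omega-\kappa/2)^2+O(e^{x/2})$. Volterra iteration now gives
\begin{equation}\label{left}
|z_-|+|z_-'|\lesssim e^{x\Im\omega},\qquad |\tilde z_+|\lesssim(1+|x|)e^{-x\Im\omega},\qquad x\le R .
\end{equation}
Both $z_-$ and $z_+$ are continuous in $(\omega,\kappa)$ for $\omega\ne0$ and holomorphic in $\Im\omega>0$. The function $z_-$ is continuous at $\omega=0$ as well.

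{\bf Step 3: the Wronskian.} We claim that
\begin{equation}\label{wronskian}
|\Wr(\tilde z_+,z_-)|\gtrsim1 .
\end{equation}
Suppose first that this fails along a sequence with $\omega_n\to0$ and $\kappa_n\to\kappa$. A subsequence of the $\tilde z_+$ converges to a solution at $\omega=0$. The limit is nonzero at $R$ and is a multiple of $z_-$. Hence $z_-=O(x^{\frac12-\nu})$ and $z_-'=O(x^{-\frac12-\nu})$ at $+\infty$, and its flux vanishes. That flux equals $\kappa/2$, so $\kappa=0$. But then $z_-''=LVz_-$ and $z_-(-\infty)=1$. Thus $z_-$ is convex and increasing, hence unbounded, which is a contradiction.

By this, Step 1 and Lemma~\ref{real}, there is a half-annulus $\{c\le|\omega|\le C,\ \Im\omega\ge0\}$ whose interior contains all zeros of $\Wr(z_+,z_-)$, for all $|\kappa|\le\sqrt2$. By the argument principle the number of zeros is independent of $\kappa$. For $\kappa=0$ there are none, because $-\partial_x^2+LV$ is selfadjoint and nonnegative. Now \eqref{wronskian} follows by compactness.

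{\bf Step 4: the kernel bound.} For $x\le x'$ we have $|\mathcal G|\lesssim|z_-(x)\tilde z_+(x')|$. If $x\le R$ then \eqref{greenbound} follows from \eqref{left} and the bound for $\tilde z_+$ on $x\ge R$. If $x\ge R$, we write $z_-$ as a combination of $\tilde z_0$ and $\tilde z_+$ with bounded coefficients and obtain
\[
|\mathcal G|\lesssim|\omega|^{-1}b_0(x)b_+(x')+1\lesssim x .
\]
The case $x\ge x'$ follows by symmetry.
\end{proof}

\subsection{Proof of Proposition~\ref{low}}\label{lowsec}
We first remove the data and the term $S$. Let $L_1=\ell_1(\ell_1+1)$ be large, and solve $P_{\kappa,L_1}z_1=S$ with $z_1=z$ on $\Sigma_{\tau_0}$. Apply Proposition~\ref{morawetz} with $A=A^q$ to the product of $z_1$, an eigenform with eigenvalue $L_1$, and an eigenvector of $\ad q$. Here $e_0=e_1/L_1$, so for large $L_1$ the last term in \eqref{LE} is absorbed. Thus $z_1$ satisfies \eqref{lowest}.

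The difference $z_2=z-z_1$ has zero data and solves
\[
P_{\kappa,L}z_2=(L_1-L)Vz_1+\tilde S+\tilde S_0\boldsymbol\delta .
\]
Since $N^{-\frac12}r^{\frac{s+1}2}V=N^{\frac12}r^{\frac{s-3}2}$, we can include the first term in $\tilde S$. Extend the right hand side by zero outside $\M(\tau_0)$. By finite speed of propagation $z_2$ is the restriction of the forward solution in $\R^{1+1}$. That solution grows at most exponentially, so for large $\Im\omega$ its Laplace transform is given by $\mathcal G$.

By \eqref{greenbound}, the kernel
\[
N(x)^{\frac12}r(x)^{\frac{s-3}2}\,|\mathcal G(x,x';\omega)|\,N(x')^{\frac12}r(x')^{-\frac{s+1}2}
\]
defines an operator on $L^2(\R)$ which is bounded uniformly in $\Im\omega>0$. Indeed, for $x,x'\ge0$ this is Schur's test with the weight $r^{-1/2}$, which applies because
\[
\int_0^\infty\min(1,\lambda)\lambda^{-1-\frac s2}\,d\lambda<\infty\qquad\text{for }0<s<2 .
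\]
In the other three quadrants the kernel is square integrable. Likewise $N^{\frac12}r^{\frac{s-3}2}\mathcal G(\cdot,0;\omega)$ is uniformly bounded in $L^2$. As $\mathcal G$ is holomorphic in the upper half-plane, the Paley--Wiener and Plancherel theorems give \eqref{lowest} for $z_2$. \qed

\section{The nonlinear estimates}

We now prove Theorem~\ref{main}, apart from the convergence of the charge. We use three levels of regularity, with weaker weights at the higher levels:
\[
p_6=p,\qquad p_7=1+\delta,\qquad p_8=\delta .
\]
For $k=6,7,8$ and $\delta\le s\le p_k$ define
\begin{gather*}
\E^k_s(\tau_0)=\sum_{|I|\le k}E_s[\psi_I](\tau_0),\\
\X^k_s(\tau_0)^2=\sum_{|I|\le k}\|\psi_I\|_{LE_s}^2+\sum_{|I|\le k-1}\iint_{|x|\le1}(e_++e_-)[\psi_I],
\end{gather*}
with norms taken in $\M(\tau_0)$. The quantity $\X^k_s(\tau_0)$ is nonincreasing in $\tau_0$ and nondecreasing in $s$.

Let $c$ be a small constant and let $\e_1=C_0\e$, where $C_0$ is large and will be chosen later. We take $\e_0$ small depending on $C_0$, and in particular so that $\e_1^4\le\e^2$. The bootstrap assumptions are
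\begin{gather}
\|\sigma\|+\|\psi\|_7+\|\dist(\rho,\Or_q)\|_\infty\le c\qquad\text{in }\M(0),\label{B1}\\
\X^k_s(\tau_0)\le\e_1\la\tau_0\ra^{-\frac{p_k-s}2}\qquad\text{for all }k,\ s\text{ and }0\le\tau_0\le T .\label{B2}
\end{gather}
Implicit constants below do not depend on $C_0$. By \eqref{B1} and Lemma~\ref{elliptic}, the square of $\X^k_s$ controls
\begin{multline}\label{controls}
\sup_u\int\bigl(r^s\|\alpha\|_{k+2}^2+V\|\psi\|_{k+1}^2\bigr)dv+\sup_v\int\bigl(N^{-1}\|\ua\|_{k+2}^2+V\|\psi\|_{k+1}^2\bigr)du\\
+\iint\bigl(f^2d^k_s+d^{k-1}_s\bigr),
\end{multline}
where
\[
d^k_s=Nr^{s-1}\|\alpha\|_{k+2}^2+N^{-1}r^{-1-\delta}\|\ua\|_{k+2}^2+Nr^{s-3}\|\psi\|_{k+1}^2 .
\]

On $\Sigma_0$ the integrals of $\|\alpha\|_{11}$ and $\|\ua\|_{11}$ are $O(\e)$. Applying \eqref{null} and \eqref{transport}, first to $\Phi$ and then to $\psi$, we find that
\begin{equation}\label{initial}
\|\sigma\|+\|\psi\|_9+\|\dist(\rho,\Or_q)\|_\infty\lesssim\e\quad\text{on }\Sigma_0,\qquad \E^k_s(0)\lesssim\e^2 .
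\end{equation}
The second bound uses $p<2\beta-1$.

The proof rests on two propositions. The first collects the bounds which follow by integration along null lines. In it we use the notation
\[
Y_j(u)=\sup_{v\ge u+1}\|\ua\|_j(u,v).
\]

\begin{proposition}\label{pointwise}
Assume \eqref{B1} and \eqref{B2}. Then in $\M(0)$ we have
\begin{gather}
\sup_u\int\|\alpha\|_8\,dv+\sup_v\int\|\ua\|_8\,du\lesssim\e_1,\label{L1}\\
\|\sigma\|+\|\psi\|_7+\|\dist(\rho,\Or_q)\|_\infty\lesssim\e_1,\label{B1better}\\
\|\psi\|_6\lesssim\e_1\la\tau\ra^{-\gamma}\min\bigl(r^{1-\delta},\la\tau\ra\bigr)^{\frac12},\label{psipoint}\\
\|\alpha\|_6\lesssim\e_1\la v\ra^{-\gamma}r^{-\frac{1+\delta}2},\qquad \|\ua\|_6\lesssim\e_1N\la\tau\ra^{-\gamma},\label{alphapoint}\\
\|Y_{k+1}\|_{L^2(\tau_0,T)}\lesssim\X^k_\delta(\tau_0),\qquad \|Y_7\|_{L^1(0,T)}\lesssim\e_1 .\label{Y}
\end{gather}
\end{proposition}

The second is the local energy estimate for the nonlinear problem.

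\begin{proposition}\label{nonlinear}
Assume \eqref{B1} and \eqref{B2}. Then
\begin{equation}\label{NLE}
\X^k_s(\tau_0)^2\lesssim\E^k_s(\tau_0)+\e_1^4\la\tau_0\ra^{-(p_k-s)} .
\end{equation}
\end{proposition}

Assuming these for now, we close the bootstrap.

\begin{proof}[Proof of Theorem~\ref{main}, except for the bound on $\rho$]
Fix $U$. By \eqref{initial} the bootstrap assumptions hold strictly for $T=0$ if $C_0$ is large. The quantities in them are continuous in $T\in[0,U-3]$, so it suffices to improve them. For \eqref{B1} this is done by \eqref{B1better}.

From \eqref{NLE} and \eqref{initial} we get $\X^k_{p_k}(\tau_0)\lesssim\e$ for $k=6,7,8$. To obtain decay let $k\in\{6,7\}$, $1+\delta\le s\le p_k$ and $\tau_0\ge2$. By \eqref{controls},
\[
\int_{\tau_0/2}^{\tau_0}\E^k_{s-1}(\tau)\,d\tau\lesssim\X^k_s(\tau_0/2)^2+\X^{k+1}_\delta(\tau_0/2)^2,
\]
where the second term accounts for $|x|\le1$. Averaging \eqref{NLE} over $[\tau_0/2,\tau_0]$ gives
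\begin{equation}\label{pigeon}
\X^k_{s-1}(\tau_0)^2\lesssim\tau_0^{-1}\bigl(\X^k_s(\tau_0/2)^2+\X^{k+1}_\delta(\tau_0/2)^2\bigr)+\e^2\tau_0^{-(p_k-s+1)} .
\end{equation}
With $(k,s)=(7,1+\delta)$ and $(k,s)=(6,p)$ this yields
\[
\X^7_\delta(\tau_0)^2+\X^6_{p-1}(\tau_0)^2\lesssim\e^2\la\tau_0\ra^{-1}.
\]
By H\"older's inequality we can interpolate in $s$. Since $p-1<1+\delta<p$, we get $\X^6_{1+\delta}(\tau_0)^2\lesssim\e^2\la\tau_0\ra^{-(p-1-\delta)}$. Now \eqref{pigeon} with $(k,s)=(6,1+\delta)$ gives
\[
\X^6_\delta(\tau_0)^2\lesssim\e^2\la\tau_0\ra^{-(p-\delta)}=\e^2\la\tau_0\ra^{-2\gamma}.
\]
Interpolating again, we obtain \eqref{B2} with $C\e$ in place of $\e_1$, where $C$ does not depend on $C_0$. We choose $C_0>C$.

Thus all of the above bounds hold uniformly in $T$ and $U$, and hence in the whole of $\M$. The bound for $\X^6_\delta$ contains \eqref{mainenergy}. Proposition~\ref{pointwise} and Lemma~\ref{sphere} give \eqref{mainpoint} for $\alpha,\ua,\sigma$ and $\psi$.
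\end{proof}

\begin{proof}[Proof of Proposition~\ref{pointwise}]
Consider a line $u=const$. On its part in $x\ge0$ we bound $\int\|\alpha\|_8dv$ by $\X^6_{1+\delta}(0)$, using Cauchy--Schwarz. On its part in $x\le0$ we have $\tau=v$. There the piece $\la v\ra\approx\lambda$ contributes $O(\e_1\lambda^{\frac12-\gamma})$, by the bound on $\X^6_\delta$, and we can sum over dyadic $\lambda$. On a line $v=const$ we argue in the same way for $\ua$, using the weight $N^{-1}$ in $x\le0$ and the decay in $x\ge0$. This proves \eqref{L1}. As a consequence, the last term in \eqref{transport} can be removed by Gronwall's inequality on any null segment, for $j\le9$.

On $\Sigma_\tau$ the fluxes bound $\|\psi\|_k$ at $x=0$, by the Sobolev inequality. Integrating $D_v\psi_I$ and $D_u\psi_I$ from there gives
\begin{equation}\label{along}
\|\psi\|_k\lesssim\X^k_s(\tau)\Bigl(1+\int_0^{\max(x,0)}r^{-s}\,dx\Bigr)^{\frac12}.
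\end{equation}
Taking $k=6$ and $s=\delta$ or $s=1+\delta$ we obtain \eqref{psipoint}. Taking $k=7$ and $s=1+\delta$ we obtain the bound for $\psi$ in \eqref{B1better}. For the other two terms there, integrate $D_u\Phi=(\dv\ua,\curl\ua)$ from $u=0$ and use \eqref{initial} and \eqref{L1}. Here we use that the distance to an orbit is gauge invariant and Lipschitz.

Next integrate the equation for $D_u\alpha$ from $u=0$. For $x\ge0$, \eqref{psipoint} gives
\[
\|\alpha\|_6\lesssim\e\la v\ra^{-\beta}+\e_1\int_0^u\la u'\ra^{-\gamma}\la v-u'\ra^{-\frac{3+\delta}2}du'\lesssim\e_1\la v\ra^{-\gamma}r^{-\frac{1+\delta}2},
\]
because $\gamma<1$ and $\beta>\gamma+\frac{1+\delta}2$. Continuing into $x\le0$ adds $O(\e_1\la v\ra^{-\gamma})$.

Similarly, integrate the equation for $D_v\ua$ from $v=0$. For $x\le0$,
\[
\|\ua\|_6\lesssim\e e^{-u/2}+\e_1\int_0^ve^{(v'-u)/2}\la v'\ra^{-\gamma}dv'\lesssim\e_1N\la v\ra^{-\gamma}.
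\]
Continuing into $x\ge0$ adds $O(\e_1\la u\ra^{-\gamma})$. This proves \eqref{alphapoint}.

Finally, integrate the same equation from a point with $1\le x\le2$ and average over that point:
\[
Y_{k+1}(u)\lesssim\int_{1\le x\le2}\|\ua\|_{k+1}\,dv+\int_{x\ge1}V\|\psi\|_{k+1}\,dv\lesssim\Bigl(\int_{x\ge1}d^k_\delta\,dv\Bigr)^{\frac12}.
\]
This gives the first bound in \eqref{Y}. The second follows from the case $k=6$ by dyadic summation, since $\gamma>\frac12$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{nonlinear}]
We abbreviate $\X=\X^k_s(\tau_0)$ and $n=\la\tau_0\ra^{-(p_k-s)/2}$, so that $\X\le\e_1n$. We first show that
\begin{equation}\label{Sbound}
\|S_I\|_{LE_s^*}\lesssim\e_1^2n,\qquad |I|\le k,
\end{equation}
using \eqref{source} and Proposition~\ref{pointwise}.

{\bf I. The source near the event horizon.} For $x\le-1$,
\[
\varpi\|S_I\|\lesssim\e_1N^{-\frac12}\bigl(\|\ua\|_{k+1}+N\|\alpha\|_{k+1}+N\|\psi\|_k\bigr)\lesssim\e_1(d^{k-1}_s)^{\frac12}.
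\]
By \eqref{controls} this has $L^2$ norm $O(\e_1\X)$.

{\bf II. The source near the photon sphere.} For $|x|\le1$ each low order factor in \eqref{source} is $O(\e_1\la\tau\ra^{-\gamma})$. So again $\varpi\|S_I\|\lesssim\e_1(d^{k-1}_s)^{1/2}$. It is essential here that only $d^{k-1}_s$ appears, since this part of \eqref{controls} does not degenerate.

{\bf III. The source near infinity.} For $x\ge1$ the last term in \eqref{source} is bounded as above. The other two are at most
\[
S_2=Y_{k+1}\|\alpha\|_6+Y_7\|\alpha\|_{k+1}.
\]
Since $k+1\le9$, the bounds \eqref{controls} and \eqref{Y} give
\[
\|r^{\frac{1+\delta}2}S_2\|_{L^2}\lesssim\bigl(\X^k_\delta(\tau_0)+\X^6_\delta(\tau_0)\bigr)\X^7_{1+\delta}(0)\lesssim\e_1^2n .
\]
In the norm $\|r^{s/2}S_2\|_{L^1_uL^2_v}$, the second term of $S_2$ contributes at most $\|Y_7\|_{L^1}\X\lesssim\e_1^2n$. For the first term we decompose dyadically, with $\la u\ra\approx\lambda\gtrsim\la\tau_0\ra$. By Cauchy--Schwarz, \eqref{Y} and the bounds \eqref{B2} for $\X^k_\delta$ and $\X^6_s$, each piece contributes
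\[
O\bigl(\lambda^{\frac12}\cdot\e_1\lambda^{-\frac{p_k-\delta}2}\cdot\e_1\lambda^{-\frac{p-s}2}\bigr)=O\bigl(\e_1^2\lambda^{\frac12-\gamma}\lambda^{-\frac{p_k-s}2}\bigr).
\]
The sum is $O(\e_1^2n)$. This proves \eqref{Sbound}.

Proposition~\ref{pointwise} also shows that \eqref{small} holds. We apply \eqref{LE} to $\psi_I$ for $|I|\le k$ and \eqref{LE2} for $|I|\le k-1$, and get
\[
\X^2\lesssim\E^k_s(\tau_0)+\e_1^4n^2+\iint f^2Nr^{s-3}\|\psi\|_k^2 .
\]
Integration by parts on the sphere gives $\|\psi\|_k\le\theta\|\psi\|_{k+1}+C_\theta\|\psi\|$ for each $\theta>0$, uniformly in the connection. Hence
\begin{equation}\label{almost}
\X^2\lesssim\E^k_s(\tau_0)+\e_1^4n^2+\iint Nr^{s-3}\|\psi\|^2 .
\end{equation}

{\bf IV. The lower order term.} To estimate the last term we compare $A$ with $A^q$ in a suitable gauge. Write $A=A^q+B$. Starting from the gauge of \eqref{data} on the sphere $u=v=0$, we impose in turn
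\[
B_v=0\text{ on }u=0,\qquad B_u=0\text{ on }v=U,\qquad B_v=0\text{ in }x\ge0,\qquad B_u=0\text{ in }x\le0 .
\]
Each step is a linear ordinary differential equation for the gauge transformation along null lines. The resulting transformation of $\M(0)$ is continuous, and it is smooth on each side of $x=0$.

Let $\mathring\nabla$ be the Levi-Civita derivative of the sphere. Along the lines on which $B_v=0$ we have
\[
D_v(\rho-q)=-\dv\alpha,\qquad D_vB_{\mathbb S}=\alpha,\qquad D_v\mathring\nabla B_{\mathbb S}=\nabla\alpha+B_{\mathbb S}\cdot\alpha,
\]
and analogous equations hold along the lines on which $B_u=0$. Each point is joined to the initial sphere by at most four such segments. So \eqref{L1} yields
\[
|\rho-q|+|B_{\mathbb S}|+|\mathring\nabla B_{\mathbb S}|\lesssim\e_1 .
\]
In $x\ge0$ we have $D_vB_u=-2V(\rho-q)$, with $B_u=0$ at $v=U$. Hence $|B_u|\lesssim\e_1/r$. The component $B_t$ is continuous across $x=0$, and in $x\le0$ we have $D_uB_v=2V(\rho-q)$. Hence $|B_v|\lesssim\e_1$ there.

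Let $P^q$ be the operator $P$ of the connection $A^q$. We use the second equation in \eqref{twoforms} for $x>0$ and the first for $x<0$. This gives
\[
(P^q+V)\psi=S_\emptyset+\tilde S+\tilde S_0\,\boldsymbol\delta(x),
\]
where
\[
|\tilde S|\lesssim\e_1\bigl(V|\psi|+V|\nabla\psi|+1_{x>0}\,r^{-1}|D_v\psi|+1_{x<0}|D_u\psi|\bigr),\qquad |\tilde S_0|\lesssim\e_1|\psi|_{x=0} .
\]
The Dirac mass appears because $D_x\psi$ is continuous while $B_x$ jumps by $O(\e_1)$. By \eqref{controls} and \eqref{trace},
\[
\|N^{-\frac12}r^{\frac{s+1}2}\tilde S\|_{L^2}+\|\tilde S_0\|_{L^2}\lesssim\e_1\X\le\e_1^2n .
\]

In this gauge let $\Pi$ be the projection onto the angular modes $\ell\le\ell_0$. Apply Proposition~\ref{low} to the finitely many coefficients of $\Pi\psi$. On $\Sigma_{\tau_0}$ the null derivatives along the cones are the same for $A$ and $A^q$. Therefore
\[
\iint Nr^{s-3}\|\Pi\psi\|^2\le C_{\ell_0}\bigl(\E^k_s(\tau_0)+\e_1^4n^2\bigr).
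\]
On the other hand $\|(1-\Pi)\psi\|\lesssim\ell_0^{-1}\|\psi\|_1$, so
\[
\iint Nr^{s-3}\|(1-\Pi)\psi\|^2\lesssim\ell_0^{-2}\X^2 .
\]
We fix $\ell_0$ so large that this term is absorbed in \eqref{almost}. This proves \eqref{NLE}.
\end{proof}

\section{The final charge}

It remains to find $q_\infty$ and to prove the bound for $\rho$ in \eqref{mainpoint}. Our bounds for $D_t\rho$ are not integrable in time. However, after averaging over the sphere, the linear part of $D_t\rho$ only moves $\rho$ within its orbit.

Let $\mu=\|\alpha\|_2^2+\|\ua\|_2^2+\|\psi\|_2^2$. By \eqref{mainenergy} and dyadic summation, $\la\tau\ra^\gamma\mu$ has integral $O(\e^2)$ over $0\le x\le1$. Hence there is $x_0\in[0,1]$ with
\begin{equation}\label{goodx}
\int_{x=x_0}\la\tau\ra^\gamma\mu\,dt\lesssim\e^2 .
\end{equation}
On the cylinder $x=x_0$ use the gauge which is parallel in time at the north pole and parallel along the meridians. It is smooth away from the south pole. Let a bar denote the spherical mean in this gauge. Integrating along the meridians gives
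\[
|A_t|\lesssim\|\alpha\|_\infty+\|\ua\|_\infty,\qquad |\rho-\bar\rho|\lesssim\|\psi\|_\infty,\qquad |A_{\mathbb S}|\lesssim\frac{\|\sigma\|_\infty}{\sin\theta}.
\]
By \eqref{null},
\[
\partial_t\rho+[A_t,\rho]=\tfrac12\dv(\ua-\alpha).
\]
We take the mean of this equation. The ordinary divergence has mean zero, as one sees by removing a small cap at the south pole. The function $1/\sin\theta$ is integrable on the sphere, and $\|\sigma\|_\infty\lesssim\|\psi\|_2$ by Lemma~\ref{sphere}. Thus
\[
\partial_t\bar\rho+[\bar A_t,\bar\rho]=O(\mu).
\]
Let $O(t)\in G$ solve $O^{-1}\partial_tO=\bar A_t$. Then $|\partial_t(O\bar\rho O^{-1})|\lesssim\mu$. By \eqref{goodx}, $O\bar\rho O^{-1}$ converges to some $q_\infty\in\g$ at the rate $\e^2\la\tau\ra^{-\gamma}$. Together with \eqref{psipoint} this gives
\[
\dist(\rho,\Or_{q_\infty})\lesssim\e\la\tau\ra^{-\gamma}\qquad\text{at }x=x_0 .
\]

We extend this bound along $\Sigma_\tau$, using $|D_v\rho|\lesssim\|\alpha\|_3$ in $x\ge0$ and $|D_u\rho|\lesssim\|\ua\|_3$ in $x\le0$. As in \eqref{along}, the integrals of these quantities are $O(\e\la\tau\ra^{-\gamma}\min(r,\la\tau\ra)^{1/2})$. This is the remaining bound in \eqref{mainpoint}. Finally, by \eqref{B1better} we may conjugate $q_\infty$ so that $|q_\infty-q|\lesssim\e$. The proof of Theorem~\ref{main} is complete. \qed

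\end{document}
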